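# Optimal regularity and analyticity of the trace of nonlocal minimal graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near a boundary jump, the trace of an $s$-minimal graph over a $C^{2,s}$ domain has exactly $\frac{1+s}2$ derivatives fewer than the boundary of the domain. It is smooth, or real analytic, if and only if that boundary is. Below the threshold $C^{2,s}$ the optimal loss doubles, and the trace may have cusps.

## 1. Introduction

A minimizer of the fractional perimeter in a vertical cylinder, with a graph as exterior datum, need not attain this datum continuously. It may climb along the wall of the cylinder and leave it at a different height. The set along which it leaves the wall is its *trace*. Dipierro, Savin and Valdinoci [DSV26] proved that, near such a jump and for a $C^{2,1}$ domain, the trace is of class $C^{1,\gamma}$ for some $\gamma>0$. Here we determine its exact regularity.

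The setting is the following. Let $n\ge2$, $s\in(0,1)$ and
$$\sigma:=\frac{1+s}2 .$$
Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz open set and $\mathcal C:=\Omega\times\mathbb R$. The $s$-perimeter of [CRS] is
$$\operatorname{Per}_s(E,O):=\iint_{(E\times E^c)\setminus(O^c\times O^c)}\frac{dX\,dY}{|X-Y|^{n+1+s}} .$$
We consider a set $E\subset\mathbb R^{n+1}$ that minimizes $\operatorname{Per}_s$ in every bounded Lipschitz subset of $\mathcal C$. As in [DSV26], $E$ is the subgraph of a function $u$ which is uniformly continuous in $\Omega$ and equals a continuous datum $u_0$ outside $\Omega$. When $\Omega$ is $C^2$, a minimizer exists and has this form [DSV16, CL]. The function $u$ is smooth in $\Omega$ by [CC].

Let $\bar u$ be the continuous extension of $u|_\Omega$ to $\overline\Omega$. We call $q_0\in\partial\Omega$ a *point of stickiness* if $\bar u(q_0)\ne u_0(q_0)$. In coordinates $(x',\xi)\in\mathbb R^{n-1}\times\mathbb R$ centered at $q_0$, we write locally
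$$\Omega=\{\xi>\varphi(x')\},\qquad \varphi(0)=0,\quad\nabla\varphi(0)=0,\qquad h(x'):=\bar u(x',\varphi(x')).$$
The trace is thus the graph of $(\varphi,h)$. We denote by $C^\beta_*$ the Hölder–Zygmund class, which is the usual Hölder class $C^\beta$ when $\beta\notin\mathbb N$.

**Theorem 1.1 (Exact regularity of the trace at points of stickiness).** *Let $q_0$ be a point of stickiness, near which $\partial\Omega$ is of class $C^{2,s}$. Then, for every $\beta\ge2+s$,*
$$\varphi\in C_*^{\beta}\ \text{ near }0\quad\Longleftrightarrow\quad h\in C_*^{\beta-\frac{1+s}2}\ \text{ near }0 .$$
*Moreover, $h$ is $C^\infty$ near $0$ if and only if $\varphi$ is, and $h$ is real analytic near $0$ if and only if $\varphi$ is.*

The exterior datum is only required to be continuous. In particular, the weighted bound on the area of its graph assumed in [DSV26] is not needed. For the domains treated there we obtain:

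**Corollary 1.2.** *If $\partial\Omega$ is $C^{2,1}$ near a point of stickiness, then the trace is of class $C^{2,\frac{1-s}2}$ near that point. The exponent is optimal for all $n\ge2$ and $s\in(0,1)$.*

The threshold $C^{2,s}$ cannot be lowered. At the threshold the trace is $C^{1,\frac{1+s}2}$, while below it the trace need not be Lipschitz.

**Theorem 1.3 (Optimal regularity below the threshold).** *Let $2<\beta<2+s$.*

*(i) If $\partial\Omega$ is $C^\beta$ near a point of stickiness, then $h\in C^{\beta-1-s}$ near $0$.*

*(ii) There are a bounded $C^\beta$ open set $\Omega$, a datum $u_0\in C_c^\infty(\mathbb R^n)$ and a point of stickiness at which $h(x_1,0,\dots,0)\ge h(0)+c|x_1|^{\beta-1-s}$ for small $x_1$, with $c>0$.*

Points of boundary continuity, and domains less regular than these, are not considered in this paper.

Near a point of stickiness, $\partial E$ solves an obstacle problem whose free boundary is the trace. In Section 2 we compare the solution with averages of its translates. This gives Theorem 1.3(i) and, for $C^{2,s}$ domains, balls of non-contact at every scale. In Section 3 we deduce that the surface leaves the wall with the exact power $1+\sigma$. This permits a hodograph transform, after which the nonlocal mean curvature is a holomorphic map between Banach spaces. Section 4 derives both implications of Theorem 1.1 from two a priori estimates for its differential. The examples are built in Section 5.

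The closest earlier work, besides [DSV26], concerns obstacle problems for *linear* nonlocal operators. For the fractional Laplacian, the regular part of the free boundary is smooth [JN, KRS] and analytic for analytic data [KRS]; these proofs use the extension problem. For translation invariant stable operators of order $2\sigma$, Abatangelo and Ros-Oton [AR] proved that $C^{\theta+\sigma}$ obstacles give $C^\theta$ free boundaries near regular points, for non-exceptional $\theta>2$; see also [BRW]. This is the same loss as in Theorem 1.1. Those results do not apply here: the equation is quasilinear, its linearization has only Hölder coefficients across the free boundary, and degenerate points must be excluded. For the trace of classical planar minimal graphs, see [DDF].

Several tools are borrowed. Lemmas 3.1 and 3.2 adapt the boundary Harnack arguments of [DSV26] and [RS19], here with unbounded right-hand sides, and the barriers in Proposition 3.3 follow [RS17]. The hodograph method goes back to [KN]. Treating translations as parameters is a device of Angenent [A], used for free boundaries in [KRS]. The nonlocal mean curvature was studied as a smooth map between Hölder spaces in [CFW]. The factorization in Lemma 4.3 is that of the Wiener–Hopf method, see [G].

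## 2. Hölder regularity of the trace and proof of Theorem 1.3(i)

### 2.1. The obstacle problem

In this subsection $\varphi\in C^2$ suffices. We write points of $\mathbb R^{n+1}$ as $X=(x,\xi)$ with $x=(x',t)\in\mathbb R^n$, where **$t$ is the vertical variable**. Thus $e_n$ is the vertical direction. Balls in $\mathbb R^n$ and $\mathbb R^{n-1}$ are denoted by $B_r$ and $B'_r$. After a reflection and a translation, $h(0)=0>u_0(0)$.

Near the origin, $E^c$ minimizes the $s$-perimeter among the sets containing the obstacle $\mathcal C^c$. By [CDS, Theorem 1.1], such a minimizer has $C^{1,\sigma}$ boundary near a contact point whenever the obstacle is $C^{1,\alpha}$ with $\alpha>\sigma$. Hence, locally,
$$E=\{\xi>w(x)\},\qquad w\in C^{1,\sigma},\qquad v:=w-\varphi\ge0,\qquad p:=\partial_tw\ge0,$$
and $D:=\{v>0\}=\{t>h(x')\}$. In $D$ the function $w$ is smooth, and $p>0$ because $u(x',w(x))=t$. Outside $D$ we have $\nabla v=0$. We set $d(x):=\operatorname{dist}(x,\{v=0\})$, so that $p\le Cd^\sigma$.

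Let $\tilde\chi_E:=\chi_{E^c}-\chi_E$ and $H_E(X):=\mathrm{p.v.}\int\tilde\chi_E(Y)|X-Y|^{-n-1-s}dY$. This quantity vanishes on $\partial E\cap\mathcal C$, and it is continuous along the graph of $w$ since $\sigma>s$. A contact point has the form $X^*-\tau e_n$, with $X^*$ on the trace and $\tau\ge0$, and $E-\tau e_n\subset E$. Therefore, near the origin,
$$H_E(x,w(x))\le0,\quad\text{with equality for }x\in\overline D. \tag{2.1}$$

All our statements are local. We dilate whenever convenient, so that what is known near the origin holds in $B_9\times(-9,9)$, with $|w|\le1$. Constants may depend on $E$, except in Section 5.

Let $F(\tau):=\int_0^\tau(1+\lambda^2)^{-\frac{n+1+s}2}d\lambda$ and, for $R\in(0,\infty]$,
$$\mathcal H_Rw(x):=\mathrm{p.v.}\int_{B_R}F\Big(\frac{w(x+y)-w(x)}{|y|}\Big)\frac{dy}{|y|^{n+s}} .$$
Let $2g(X)$ be the integral of $\tilde\chi_E(X+Y)|Y|^{-n-1-s}$ over $Y\notin B_4\times(-4,4)$. Then $g$ is Lipschitz, as the convolution of a bounded function with a $BV$ kernel. It is nondecreasing in $t$, because $E$ is a subgraph. Integrating in $\xi$, we rewrite (2.1) as
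$$\mathcal H_4w+g(x,w)\le0\ \text{ in }B_4,\quad\text{with equality in }D. \tag{2.2}$$
Differentiation gives
$$-C\le\mathcal Lp\le Cp,\qquad|\mathcal L\partial_iw|\le C\qquad\text{in }D\cap B_4, \tag{2.3}$$
where
$$\mathcal Lf(x):=\mathrm{p.v.}\int_{B_4}\frac{f(x+y)-f(x)}{|y|^{n+2\sigma}}\,a(x,y)\,dy,\qquad a(x,y):=F'\Big(\frac{w(x+y)-w(x)}{|y|}\Big).$$
The coefficient satisfies
$$c\le a\le1,\qquad|a(x,y)-a_0(x,y)|\le C|y|^\sigma, \tag{2.4}$$
with $a_0$ even and $0$-homogeneous in $y$. Since $\sigma>s$, it follows that
$$|\mathcal Lf(x)|\le C|\nabla f(x)|+C\int_0^4\Big(\operatorname*{osc}_{B_\rho(x)}\nabla f\Big)\frac{d\rho}{\rho^{1+s}} . \tag{2.5}$$
In particular $|\mathcal L\zeta|\le Cr^{-2\sigma}$ for a cutoff function $\zeta$ at scale $r\le1$. We also fix a ball $B^\star\Subset D\cap B_1$, near which $p\ge c$.

### 2.2. Sliding averages of translates

**Proposition 2.1.** *Let $\varphi\in C^\beta$ with $2<\beta\le2+s$, and let $\theta:=\beta-1-s$. There are $K,r_0>0$ with the following property. Let $r\le r_0$, let $y_1,\dots,y_k\in\overline{B'_r}\times\{0\}$, and let $\lambda_i\ge0$ have sum $1$. Assume that either*

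*(a) $\beta<2+s$ and $k=1$, or*

*(b) $\beta=2+s$ and $\sum\lambda_iy_i=0$.*

*Then $v(x)\le\sum\lambda_i\,v(x+y_i+Kr^\theta e_n)$ for all $x\in B_1$.*

*Proof.* Put $\tau:=Kr^\theta$, which is small if $r_0$ is chosen after $K$. Define
$$w_i:=w(\cdot+y_i+\tau e_n),\quad\bar w:=\sum\lambda_iw_i,\quad\phi:=\varphi-\sum\lambda_i\varphi(\cdot+y_i),\quad f:=w-\bar w-\phi .$$
We must show that $f\le0$ in $B_1$. By monotonicity in $t$, we have $f\le C_1r$ in $B_7$ and $f\le C_1r-c\tau$ in $B^\star$.

Suppose that $f(\bar x)>0$ with $\bar x\in B_1$. Then $\tilde f:=f-C_1r|x-\bar x|^2$ has a positive maximum at some $x^*\in B_2$. Since $f(x^*)>0$, we have $x^*\in D$. At $x^*$ we also have $w_i-w\ge-Cr$ and $\bar w-w\le Cr$, whence $\sum\lambda_i|w_i-w|\le Cr$. By (2.2) and the properties of $g$,
$$\mathcal H_4w(x^*)-\sum\lambda_i\mathcal H_4w_i(x^*)\ge-Cr. \tag{2.6}$$

We claim that
$$\Big|\mathcal H_4\bar w(x^*)-\sum\lambda_i\mathcal H_4w_i(x^*)\Big|\le Cr. \tag{2.7}$$
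The function $J(S):=F(\sum\lambda_iS_i)-\sum\lambda_iF(S_i)$ is odd. With $\operatorname{osc}S:=\max|S_i-S_j|$, it satisfies $|J|\le C(\operatorname{osc}S)^2$ and $\sum|\partial_iJ|\le C\operatorname{osc}S$. The slopes $S_i(y):=(w_i(x^*+y)-w_i(x^*))/|y|$ satisfy
$$\operatorname{osc}S(y)\le C\min\{r^\sigma,r|y|^{\sigma-1}\},\qquad|S_i(y)+S_i(-y)|\le C|y|^\sigma .$$
Pairing $y$ with $-y$ in $B_r$, we bound the left side of (2.7) by
$$C\int_{B_r}r^\sigma|y|^{\sigma-n-s}dy+C\int_{B_r^c}r^2|y|^{2\sigma-2-n-s}dy\le Cr,$$
because $2\sigma-s=1$.

Now $\mathcal H_4w-\mathcal H_4\bar w=\tilde{\mathcal L}(w-\bar w)$, where the coefficient of $\tilde{\mathcal L}$ satisfies (2.4). We have $|\nabla\phi|\le Cr$ and $|D^2\phi|\le Cr^{\beta-2}$. For $\rho\ge r$, the oscillation of $\nabla\phi$ on a ball of radius $\rho$ is at most $Cr\rho^{\beta-2}$ in case (a). In case (b) it is at most $Cr^{1+s}$, by Taylor's formula for $\nabla\varphi$. In both cases (2.5) gives $|\tilde{\mathcal L}\phi|\le Cr^\theta$.

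Finally, since $x^*$ is a positive maximum, $\tilde{\mathcal L}\tilde f(x^*)\le c\int_{B^\star}\tilde f\le Cr-c\tau$. Together with (2.6) and (2.7), this yields $\tau\le Cr^\theta$, which is false for large $K$. ∎

*Proof of Theorem 1.3(i).* By case (a), $h(x'+y')\le h(x')+K|y'|^\theta$ for all small $x'$ and $y'$. ∎

**Corollary 2.2.** *If $\varphi\in C^{2,s}$, then for all $x_0\in\partial D$ near $0$ and all small $r$, the set $D\cap B_r(x_0)$ contains a ball of radius $cr$.*

*Proof.* Let $S$ be the set of $y\in\overline{B'_r}\times\{0\}$ such that $v(x_0+y+(K+1)re_n)=0$. Since $v(x_0+re_n)>0$, case (b) shows that $0$ is not in the convex hull of $S$. Hence $S$ misses a half of $B'_r$. The vertical half-cylinder above the corresponding half-ball lies in $D$. ∎

## 3. Detachment from the cylinder

In Sections 3 and 4 we assume that $\varphi\in C^{2,s}$.

### 3.1. Boundary Harnack inequalities

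We call a function *admissible* if it is bounded and continuous in $B_7$, of class $C^2$ in $D$, and zero outside $D$. For such a function, a dilation changes $\mathcal Lf$ only by a positive factor and a bounded term.

**Lemma 3.1.** *If $f$ is admissible and $\mathcal Lf\ge-C$ in $D\cap B_2$, then $f\le C'p$ in $B_1$.*

*Proof.* Suppose that $\eta f(\bar x)>p(\bar x)$ with $\bar x\in B_1$ and $\eta>0$. Then $\tilde f:=\eta f-p-\eta\|f\|_\infty|x-\bar x|^2$ has a positive maximum at some $x^*\in D\cap B_2$, where $p(x^*)\le C\eta$. By (2.3),
$$-C\eta\le\mathcal L\tilde f(x^*)\le c\int_{B^\star}\tilde f\le C\eta-c .$$
Hence $\eta$ is bounded below. ∎

**Lemma 3.2.** *Let $f,e$ be admissible and $\epsilon>0$. Assume that, in $D\cap B_2$,*
$$|f|\le Cp,\qquad0\le e\le Cd^\epsilon p,\qquad|\mathcal Lf|\le C+\mathcal Le .$$
*Then there are $\gamma,C'>0$ such that, for each $x_0\in\partial D\cap B_1$ and some $A(x_0)\in\mathbb R$,*
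$$|f-A(x_0)p|\le C'|x-x_0|^\gamma p\quad\text{in }B_1(x_0).$$

*Proof.* We center the coordinates at $x_0$ and set, for $r\le1$,
$$T(r):=\int_{B_1}\frac{p(y)\,dy}{\max\{r,|y|\}^{n+2\sigma}}\ge c .$$

*Step 1: growth of $T$.* By Corollary 2.2 there is a cutoff $\zeta\in C_c^\infty(D\cap B_{r/2})$ at scale $r$ which equals $1$ on a ball of radius $cr$. Let $\lambda$ be the largest number with $\lambda\zeta\le p$, and let $x^*\in D$ be a touching point. By (2.3),
$$cT(r)-C\lambda r^{-2\sigma}\le\mathcal L(p-\lambda\zeta)(x^*)\le C\lambda r^{-2\sigma}.$$
Thus $\lambda\ge cr^{2\sigma}T(r)$, and
$$\int_{B_{r/2}}p\ge cr^{n+2\sigma}T(r). \tag{3.1}$$
It follows that $T(r/2)\ge(1+c)T(r)$. So there is $\epsilon_0>0$ with
$$T(R)\le C(r/R)^{\epsilon_0}T(r)\quad(r\le R\le1),\qquad T(r)\ge cr^{-\epsilon_0}. \tag{3.2}$$

*Step 2: for $r\le1/4$,*
$$\sup_{B_r}p\le Cr^{2\sigma}T(r). \tag{3.3}$$
Let $x^*$ maximize $(4r^2-|x|^2)^np(x)$ in $B_{2r}$. Put $m:=p(x^*)$ and $\delta:=(2r-|x^*|)/2$. A multiple $\Pi$ of $(4r^2-|x|^2)^{-n}$ touches $p$ from above at $x^*$. In $B_\delta(x^*)$ we have $\Pi\ge cm$ and $|D^j\Pi|\le Cm\delta^{-j}$. For $\kappa\in(0,1)$,
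$$-C\le\mathcal Lp(x^*)\le\frac{Cm}{\delta^{2\sigma}}-\frac c{(\kappa\delta)^{n+2\sigma}}\int_{B_{\kappa\delta}(x^*)}(\Pi-p)+C\Big(\frac r\delta\Big)^{n+2\sigma}T(r).$$
The integral is at least $cm(\kappa\delta)^n-Cr^{n+2\sigma}T(r)$. Choosing $\kappa$ small, we get $m\delta^n\le Cr^{n+2\sigma}T(r)$, which gives (3.3).

*Step 3: iteration.* We may assume that $\epsilon<\epsilon_0$. Let $\gamma<\epsilon/2$. We construct nested intervals $[a_k,b_k]$ of length $K4^{-k\gamma}$ such that $a_kp\le f\le b_kp$ in $B_{4^{-k}}$. For $k\le k_0$ we take symmetric intervals and $K\ge1$ large. The constants below do not depend on $K$.

Suppose that the intervals are given up to some $k\ge k_0$. Put $r:=4^{-k}$, $\omega:=Kr^\gamma$ and $T:=T(r)$. The functions $f_1:=(f-a_kp)/\omega$ and $f_2:=(b_kp-f)/\omega$ are nonnegative in $B_r$ and have sum $p$. By (3.1) and symmetry, we may assume that $\int_{B_r}f_1\ge cr^{n+2\sigma}T$.

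For small $\eta>0$, let $\Psi:=f_1-e/\omega-2\eta p$. If $k_0$ is large, then:

- $\Psi\ge f_1-3\eta p\ge-C_1\eta r^{2\sigma}T$ in $B_r$, by (3.3);
- $\Psi\ge-(4^{i\gamma}-1+C4^{i\epsilon}r^{\epsilon-\gamma}+2\eta)\,p$ in $B_{4^ir}$ for $1\le i\le k$, by nestedness;
- $|\Psi|\le Cr^{-\gamma}$ everywhere, and $\mathcal L\Psi\le Cr^{-\gamma}$ in $D\cap B_1$.

Let $\zeta\ge0$ be a cutoff at scale $r$, equal to $0$ in $B_{r/4}$ and to $1$ outside $B_{r/2}$. Suppose that $\Psi<0$ somewhere in $B_{r/4}$. Then $\Psi+C_1\eta r^{2\sigma}T\zeta$ has a negative minimum over $B_r$ at some $x^*\in D\cap B_{r/2}$. Evaluating $\mathcal L$ at $x^*$ and using (3.2), we find
$$Cr^{-\gamma}+C\eta T\ge(c-C\eta)T-CT\sum_{i\ge1}4^{-i\epsilon_0}\big(4^{i\gamma}-1+4^{i\epsilon}r^{\epsilon-\gamma}+\eta\big).$$
Since $r^{-\gamma}\le Cr^{\epsilon_0-\gamma}T$, this is false if we choose first $\eta$ small, then $\gamma$ small, then $k_0$ large.

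Hence $f_1\ge2\eta p$ in $B_{r/4}$. Requiring also $1-4^{-\gamma}\le2\eta$, we obtain the next interval. The number $A(x_0)$ is the common point of all the intervals. ∎

### 3.2. The rate of detachment

We use Whitney's extension theorem [St, Chapter VI] in the following form. If $f\in C^{1,\nu}$ with $\nu\in(0,1)$, there is $f^\sharp\in C^{1,\nu}\cap C^\infty(D)$ such that
$$|f^\sharp-f|\le Cd^{1+\nu},\qquad|D^2f^\sharp|\le Cd^{\nu-1}\ \text{ in }D.$$

**Proposition 3.3.** *There is $\gamma\in(0,1-\sigma)$ such that $h\in C^{1,\gamma}$ near $0$ and, for $x_0\in\partial D$ and $x$ near $0$,*
$$p(x)=c(x_0)\,(t-h(x'))_+^\sigma\,\big(1+O(|x-x_0|^\gamma)\big),\qquad c\le c(x_0)\le C. \tag{3.4}$$

*Proof. Step 1: a first lower bound.* Let $\tilde d\approx d$ be a regularized distance, with $|D^j\tilde d|\le Cd^{1-j}$. We estimate $\mathcal L\tilde d^{\,2\sigma-\epsilon}$ at $x\in D$, writing $d=d(x)$.

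The ball $B_{d/2}(x)$ and the term $-\tilde d(x)^{2\sigma-\epsilon}$ outside it contribute at least $-Cd^{-\epsilon}$, with $C$ independent of $\epsilon$. Fix $K$ large. By Corollary 2.2, for each $\rho=K^jd\le1$ with $j\ge1$, the annulus $B_{2\rho}(x)\setminus B_{2\rho/K}(x)$ contains a ball of radius $c\rho$ on which $\tilde d\ge c\rho$. These balls contribute at least $c\epsilon^{-1}d^{-\epsilon}-C_\epsilon$.

Hence there is $\epsilon_1>0$ such that
$$\mathcal L\tilde d^{\,2\sigma-\epsilon}\ge d^{-\epsilon}-C_\epsilon\qquad\text{for }0<\epsilon\le\epsilon_1 .$$
By Lemma 3.1, $p\ge cd^{2\sigma-\epsilon_1}$.

*Step 2: $h\in C^{1,\gamma}$.* For $i<n$, let $f:=\partial_iw-(\partial_i\varphi)^\sharp$, with $\nu=s$, and let $e:=\tilde d^{\,2\sigma-\epsilon_1/2}$. By (2.3), (2.5) and Step 1,
$$|\mathcal Lf|\le C(1+|\log d|)\le C+\mathcal Le,\qquad e\le Cd^{\epsilon_1/2}p,\qquad|f-\partial_iv|\le Cd^{2\sigma}\le Cd^{\epsilon_1}p .$$
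Lemma 3.1, applied to $e\pm f$, gives $|f|\le Cp$. Lemma 3.2 then provides bounded vectors $A(x_0)$ with $|\nabla_{x'}v-A(x_0)p|\le Cr^\gamma p$ in $B_r(x_0)$.

So, in this ball, $\pm v$ is nondecreasing in the direction $(y',-A\cdot y'\pm Cr^\gamma|y'|)$. Therefore $|h(x_0'+y')-h(x_0')+A\cdot y'|\le C|y'|^{1+\gamma}$, and $h\in C^{1,\gamma}$. We may assume that $\gamma<(1-\sigma)/2$.

*Step 3: barriers.* Let $\rho:=(t-h)^\sharp$, so that $\rho_+\approx d$ near $0$. Let $\epsilon:=\sigma\gamma/2$ and $b\in\{\sigma,\sigma+\epsilon\}$. Fix $x\in D$ and let $\ell$ be the affine Taylor polynomial of $\rho$ at $x$.

The function $|\rho_+^b-\ell_+^b|(x+y)$ is at most $C|y|^{b(1+\gamma)}$, and at most $Cd^{b+\gamma-2}|y|^2$ when $|y|\le cd$. Hence
$$|\mathcal L(\rho_+^b-\ell_+^b)(x)|\le Cd^{b(1+\gamma)-2\sigma}.$$
In $\mathcal L\ell_+^b(x)$ we now replace $a$ by $a_0$ and $B_4$ by $\mathbb R^n$. The error is at most
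$$C+C\int_{B_4}\min\{d^{b-1}|y|,|y|^b\}\,|y|^{-n-\sigma}dy\le C(1+|\log d|).$$
In polar coordinates, the resulting integral equals $\kappa_b\,\rho(x)^{b-2\sigma}$ times a factor comparable to $1$, where
$$\kappa_b:=\mathrm{p.v.}\int_{\mathbb R}\frac{(1+\tau)_+^b-1}{|\tau|^{1+2\sigma}}\,d\tau .$$
It is classical that $\kappa_\sigma=0$ and that $\kappa_b>0$ for $\sigma<b<2\sigma$. Thus $|\mathcal L\rho_+^\sigma|\le C+\mathcal L\rho_+^{\sigma+\epsilon}$.

Lemma 3.1, applied to $\rho_+^\sigma+\rho_+^{\sigma+\epsilon}$, gives $p\ge cd^\sigma$, so $p\approx d^\sigma$. Lemma 3.2 with $f=\rho_+^\sigma$ and $e=\rho_+^{\sigma+\epsilon}$ now gives (3.4), with a smaller $\gamma$. ∎

**Corollary 3.4 (Hodograph transform).** *For small $z$ with $z_n\ge0$, let*
$$U(z):=\bar u\big(z',\varphi(z')+z_n^{1+\sigma}\big).$$
*Then $U(\cdot,0)=h$ and, for some $\gamma\in(0,1-\sigma)$,*
$$|\nabla U|\le C,\qquad\partial_nU\ge c,\qquad|D^2U|\le Cz_n^{\gamma-1}. \tag{3.5}$$

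*Proof.* Extend $w$ to a compactly supported $C^{1,\sigma}$ function. Its epigraph agrees with $E$ near $0$. So, in $D$ and near $0$,
$$\mathcal H_\infty w=\tilde g(x,w),\qquad\text{with }\tilde g\text{ real analytic}. \tag{3.6}$$
By [F, Theorem 1.5], a Lipschitz solution of $\mathcal H_\infty w=f$ has interior $C^2$ bounds if $f$ is Lipschitz. It has interior $C^{k+1,\nu}$ bounds if $f\in C^{k,\nu}$ with $k\ge1$. These bounds depend on the data only through the local Lipschitz norm of $w$ and the norm of $f$. Rescaling (3.6) from $B_{d/2}(x)$ and iterating, we get $|D^kw|\le C_kd^{1-k}$ for all $k\ge1$.

Fix $x\in D$ and $x_0:=(x',h(x'))$. Let $\ell$ and $\ell_\varphi$ be the affine Taylor polynomials of $t-h$ and $\varphi$ at $x_0$, and let $c_0:=c(x_0)/(1+\sigma)$. Integrating (3.4) in $t$, we get
$$|w-\ell_\varphi-c_0\ell^{1+\sigma}|\le Cd^{1+\sigma+\gamma}\quad\text{in }B_{cd}(x).$$
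We interpolate this with the bound on $D^kw$, for $k$ large. It follows that $v=c_0\ell^{1+\sigma}(1+R)$, with $|D^jR|\le Cd^{\gamma/2-j}$ for $j\le2$.

Hence $\varrho:=v^{1/(1+\sigma)}$ satisfies $|\nabla\varrho|\le C$, $\partial_t\varrho\ge c$ and $|D^2\varrho|\le Cd^{\gamma/2-1}$. Since $z\mapsto(z',U(z))$ is the inverse of $x\mapsto(x',\varrho(x))$, we obtain (3.5) after renaming $\gamma$. ∎

## 4. Higher regularity of the trace and proof of Theorem 1.1

### 4.1. The nonlocal mean curvature as a holomorphic map

Let $Q_j:=B'_j\times(-j,j)$, $Q_j^+:=Q_j\cap\{z_n>0\}$ and $Q:=Q_4$. Fix $0<\alpha<\min\{s,\gamma\}$, with $\gamma$ as in (3.5), and put
$$\mu:=\sigma+\alpha<1,\qquad P(z):=(z_n)_+^{1+\sigma},\qquad R_f(y,z):=f(z)-f(y)-\nabla f(y)\cdot(z-y).$$
We write $P':=\partial_nP$. Note that $\mu-s=1+\alpha-\sigma<\sigma$. All function spaces in this section are complex.

Let $\mathcal X_\alpha$ be the Banach space of functions $U\in C^1(\overline Q)$ such that $U(z',-z_n)=2U(z',0)-U(z)$ and
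$$\|U\|_{\mathcal X_\alpha}:=\|U\|_{C^1}+\sup_{y,z\in Q^+}(y_n+z_n+|y-z|)^\sigma\frac{|\nabla U(y)-\nabla U(z)|}{|y-z|^\mu}<\infty .$$
It embeds in $C^{1,\alpha}(\overline Q)$. A bound $|D^2U|\le Kz_n^{\gamma-1}$ in $Q^+$ implies
$$|\nabla U(y)-\nabla U(z)|\le CK|y-z|\,(y_n+z_n+|y-z|)^{\gamma-1},$$
so it controls the seminorm of $\mathcal X_\gamma$.

For $Y=(\Phi,W):Q\to\mathbb C^n\times\mathbb C$ and $\kappa\in\mathbb C$, define
$$\mathcal N(\kappa,Y)(z):=\int_Q\frac{\det\big(\partial_1Y(y),\dots,\partial_nY(y),\,Y(z)-Y(y)\big)}{\big[\sum_j(\Phi_j(z)-\Phi_j(y))^2+\kappa^2(W(z)-W(y))^2\big]^{\frac{n+1+s}2}}\,dy .$$
If $\Phi$ is a real orientation preserving diffeomorphism and $W=w\circ\Phi$, the numerator is $\det D\Phi(y)\,R_w(\Phi(y),\Phi(z))$. On the other hand, the divergence theorem in the epigraph of $w$ gives
$$s\,\mathcal H_\infty w(x)=\int_{\mathbb R^n}\frac{R_w(y,x)\,dy}{\big(|x-y|^2+(w(x)-w(y))^2\big)^{\frac{n+1+s}2}} .$$
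The part of this integral outside a neighborhood of $x$ is an analytic function of $(x,w(x))$. Therefore, with $w_r:=r^{-1-\sigma}w(r\,\cdot)$ and $r$ small, equation (3.6) becomes
$$\mathcal N(r^\sigma,Y)=G(Y)\quad\text{at the points where }r\Phi\in D,\qquad Y=(\Phi,w_r\circ\Phi). \tag{4.1}$$
Here $G$ is real analytic near the graph of $w_r$ over $\Phi(Q)$. It depends on $r$ and on the set $\Phi(Q)$, but *not on the parametrization $\Phi$ of this set*.

Fix a real linear function $\ell$ with $b:=\partial_n\ell>0$. Let $Mz:=(z',\ell(z))$ and
$$\mathcal N_0W:=\mathcal N(0,(M,W))=b\int_Q\frac{R_W(y,\cdot)\,dy}{|M(y-\cdot)|^{n+1+s}},$$
$$L_0W(z):=sb\;\mathrm{p.v.}\int_{\mathbb R^n}\frac{W(y)-W(z)}{|M(y-z)|^{n+1+s}}\,dy .$$
For a kernel $k=k(y-z)$ homogeneous of degree $-n-1-s$, we have
$$R_W(y,z)\,k=s\,(W(y)-W(z))\,k+\operatorname{div}_y\big[(W(y)-W(z))(y-z)\,k\big]. \tag{4.2}$$
So, for bounded $W$, the function $L_0W-\mathcal N_0W$ is the integral defining $\mathcal N_0W$ taken over $\mathbb R^n\setminus Q$.

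**Lemma 4.1.** *(i) The map $\mathcal N$ is holomorphic from a neighborhood of $(0,(M,0))$ in $\mathbb C\times C^{1,\mu}(\overline Q;\mathbb C^{n+1})$ to $C^{\mu-s}(\overline{Q_3})$.*

*(ii) The map*
$$(\kappa,\Theta,\phi,U)\longmapsto\mathcal N\big(\kappa,(\Theta(z'),\,U(z),\,\phi(z')+P(z))\big)$$
*is holomorphic from a neighborhood of $(0,\mathrm{id},0,\ell)$ in $\mathbb C\times C^{1,\mu}(\overline{B'_4};\mathbb C^{n-1})\times C^{1,\mu}(\overline{B'_4})\times\mathcal X_\alpha$ to $C^{\mu-s}(\overline{Q_3^+})$.*

*Proof.* In a small neighborhood, the bracket in the denominator is $|M(z-y)|^2$ times a number close to $1$, so its power is well defined. For fixed $z$, the integral is holomorphic along complex lines, by the bounds below. By Cauchy's estimates, it then suffices to bound the $C^{\mu-s}$ norm uniformly.

Fix $z,\bar z$, put $\rho:=|z-\bar z|$, and let $\zeta$ range over the segment $[z,\bar z]$. Call $I(y,\zeta)$ *good* if
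$$|I|+|y-\zeta|\,|\nabla_\zeta I|\le C(|y-\zeta|+\rho)^\alpha\,|y-\zeta|^{\sigma-s-n}.$$
In this case $\int_Q|I(y,z)-I(y,\bar z)|\,dy\le C\rho^{\mu-s}$. To see this, use the bound on $I$ in $B_{2\rho}(z)$ and the bound on $\nabla_\zeta I$ outside.

The integrand of $\mathcal N$ at $\zeta$ is $N(y)\cdot R_Y(y,\zeta)\,k(y,\zeta)$. Here $N$ is the bounded vector of cofactors of $DY$, and $|k|+|y-\zeta||\nabla_\zeta k|\le C|y-\zeta|^{-n-1-s}$. Since $\nabla_\zeta R_f=\nabla f(\zeta)-\nabla f(y)$, each $C^{1,\mu}$ component of $Y$ gives a good term. This proves (i), and handles $\Theta$ and $\phi$ in (ii).

The cofactor multiplying $R_U$ is $\pm P'(y)\det D\Theta(y')$. It vanishes for $y_n\le0$ and is $O(y_n^\sigma)$ otherwise. By the definition of $\mathcal X_\alpha$, this term is good too.

There remains $\det D\Phi(y)\,R_P\,k$, whose integral is bounded since $|R_P|+|y-\zeta||\nabla_\zeta R_P|\le C|y-\zeta|^{1+\sigma}$. Let $k_z(y-\zeta)$ be obtained from $k$ by replacing $Y(\zeta)-Y(y)$ with $DY(z)(\zeta-y)$. As $Y\in C^{1,\alpha}$, the function
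$$R_P\,\big[\det D\Phi(y)\,k-\det D\Phi(z)\,k_z\big]$$
is good. We claim that
$$\int_{\mathbb R^n}\big[R_P(y,z)k_z(y-z)-R_P(y,\bar z)k_z(y-\bar z)\big]dy=0\qquad\text{if }z_n,\bar z_n>0. \tag{4.3}$$
Outside $Q$ this integrand is $O(\rho|y|^{-n-\sigma})$. So (4.3) shows that its integral over $Q$ is $O(\rho)$, which completes the proof.

To prove (4.3), integrate in $y'$. Since $k_z$ is even and homogeneous, this reduces the claim to one dimension, with kernel $|y-\zeta|^{-2-s}$. By (4.2),
$$\int_{-R}^R\frac{R_P(\zeta+\tau,\zeta)}{|\tau|^{2+s}}d\tau=s\;\mathrm{p.v.}\!\int_{-R}^R\frac{P(\zeta+\tau)-P(\zeta)}{|\tau|^{2+s}}d\tau+\frac{P(\zeta+R)+P(\zeta-R)-2P(\zeta)}{R^{1+s}} .$$
As $R\to\infty$, the $\zeta$-derivative of the right side tends to $0$ locally uniformly in $\zeta>0$, because $\kappa_\sigma=0$. A bounded shift of the interval of integration changes the left side by $O(R^{-\sigma})$. This gives (4.3). ∎

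Up to a linear change of variables, $L_0$ is a multiple of $(-\Delta)^\sigma$. It therefore satisfies the interior Schauder estimate
$$\|\omega\|_{C^{1,\mu}(B_{1/2})}\le C\big(\|\omega\|_{L^\infty(\mathbb R^n)}+[L_0\omega]_{C^{\mu-s}(B_1)}\big). \tag{4.4}$$
The seminorm suffices on the right, since testing against a cutoff controls a mean of $L_0\omega$.

We first apply these tools in the interior, together with the two lemmas of the Appendix.

**Proposition 4.2.** *The hypersurface $\partial E\cap\mathcal C$ is real analytic. In particular, $w$ is analytic in $D$.*

*Proof.* Near a given point, write the surface as the graph of a smooth function over its tangent plane. We call this function $w$ in the present proof. Then (4.1) holds in all of $Q$, and $w_r\to0$ in $C^{1,\mu}(\overline Q)$ as $r\to0$.

Let $\chi\in C_c^\infty(B_\rho)$ equal $1$ near $0$. For $\lambda\in\mathbb C^n$ and $\psi\in C^{1,\mu}$ vanishing outside $B_\rho$, set
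$$Y:=(\mathrm{id}+\lambda\chi,\ w_r+\psi),\qquad\mathcal F(\lambda,\psi):=\big(\lambda,\ \mathcal N(r^\sigma,Y)-G(Y)\big).$$
By Lemma 4.1(i) with $M=\mathrm{id}$, (4.2) and (4.4),
$$\|\psi\|_{C^{1,\mu}}\le C\|D\mathcal F(0)(0,\psi)\|+o_r(1)\|\psi\|_{C^{1,\mu}}+C_r\|\psi\|_{C^1}.$$
Also $\|\psi\|_{C^1}\le C\rho^\mu\|\psi\|_{C^{1,\mu}}$. Choosing first $r$ and then $\rho$ small, we see that $D\mathcal F(0)$ is bounded below.

For small real $\lambda$, the function $\psi_\lambda:=w_r\circ(\mathrm{id}+\lambda\chi)-w_r$ satisfies $\mathcal F(\lambda,\psi_\lambda)=(\lambda,0)$, by (4.1). By Lemma A.1, $\lambda\mapsto\psi_\lambda(0)=w_r(\lambda)$ is analytic. ∎

### 4.2. Two estimates for the linearized problem

Let $\mathcal A(\phi,\psi)$ be the differential of the map in Lemma 4.1(ii) at $(0,\mathrm{id},0,\ell)$, in the direction $(0,0,\phi,\psi)$.

**Lemma 4.3.** *Let $\phi\in C^{1,\mu}$ and $\psi\in\mathcal X_\alpha$ vanish for $|z'|\ge1$. Put*
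$$\Lambda:=\|\mathcal A(\phi,\psi)\|_{C^{\mu-s}(Q_3^+)}+\|\phi\|_{C^1}+\|\psi\|_{C^1}.$$
*Then, denoting by $\|\cdot\|_{\mathcal X_\alpha(Q_2)}$ the norm computed in $Q_2$,*
$$\|\psi\|_{\mathcal X_\alpha(Q_2)}\le C\big(\Lambda+\|\phi\|_{C^{1,\mu}}\big), \tag{4.5}$$
$$\|\phi\|_{C^{1,\mu}}\le C\big(\Lambda+\|\psi(\cdot,0)\|_{C^{1,\alpha}}\big). \tag{4.6}$$

*Proof.* We use two results of [AR, Theorem 1.4 and Corollary 2.3], for a flat boundary. First, if $\omega$ is bounded and continuous and vanishes in $\{z_n\le0\}$, then
$$\|\omega/z_n^\sigma\|_{C^{1,\alpha}(\overline{Q_{5/2}^+})}\le C\big(\|L_0\omega\|_{C^{1+\alpha-\sigma}(Q_{11/4}^+)}+\|\omega\|_{L^\infty(\mathbb R^n)}\big). \tag{4.7}$$
Second, $L_0(\zeta\,(z_n)_+^\sigma)\in C^{\mu-s}(\overline{Q_3^+})$ for every $\zeta\in C_c^\infty(\mathbb R^n)$.

*Step 1: identification of $\mathcal A$.* Let $\tilde\psi:=b^{-1}\zeta_0(z_n)\psi$, where $\zeta_0\in C_c^\infty(-4,4)$ equals $1$ on $[-\frac72,\frac72]$. The contribution of $\psi-b\tilde\psi$ to $\mathcal A$ is a nonsingular integral, whose $C^1(Q_3)$ norm is at most $C\|\psi\|_{C^1}$.

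By linearity we may take $\phi$ and $\psi$ real. For small $\tau$, the map $\Psi_\tau:=\mathrm{id}+\tau\tilde\psi e_n$ is a diffeomorphism of $Q$. A change of variables gives
$$\mathcal N\big(0,(z',\ \ell+\tau b\tilde\psi,\ P\circ\Psi_\tau)\big)=(\mathcal N_0P)\circ\Psi_\tau .$$
We differentiate at $\tau=0$, at a fixed $z\in Q_3^+$. This is legitimate because $\mathcal N(0,\cdot)$ is linear in $W$, and $(P\circ\Psi_\tau-P)/\tau\to P'\tilde\psi$ both in $W^{1,1}(Q)$ and in $C^{1,\mu}$ near $z$. We find that the contribution of $b\tilde\psi$ to $\mathcal A$ is
$$-\mathcal N_0(P'\tilde\psi)+\tilde\psi\,\partial_n\mathcal N_0P .$$
By (4.3), $\mathcal N_0P\in C^{1,\sigma}(\overline{Q_3^+})$. The contribution of $\phi$ is $\mathcal N_0\phi$. Using (4.2) and $\mu-s<\sigma$, we conclude that
$$\omega:=\phi-P'\tilde\psi\qquad\text{satisfies}\qquad\|L_0\omega\|_{C^{\mu-s}(Q_3^+)}+\|\omega\|_\infty\le C\Lambda. \tag{4.8}$$

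*Step 2: proof of (4.5).* Let $K:=\Lambda+\|\phi\|_{C^{1,\mu}}$. Since $\|L_0\phi\|_{C^{\mu-s}}\le CK$, estimates (4.7) and (4.8) give $\|\tilde\psi\|_{C^{1,\alpha}(Q^+_{5/2})}\le CK$.

Fix $z\in Q_2^+$ and let $T$ be the affine Taylor polynomial of $\tilde\psi$ at $z^0:=(z',0)$. Let $\tilde\omega:=P'(\tilde\psi-\zeta T)$, where $\zeta$ is a fixed cutoff equal to $1$ on $Q$. Then
$$|\tilde\omega(y)|\le CK|y-z^0|^{1+\mu}\ \text{ in }\mathbb R^n,\qquad[L_0\tilde\omega]_{C^{\mu-s}(Q_3^+)}\le CK .$$
In $B_{z_n/4}(z)$, the part of $\tilde\omega$ outside $B_{4z_n}(z^0)$ contributes to $L_0\tilde\omega$ a function whose gradient is at most $CKz_n^{\mu-s-1}$. The rescaled estimate (4.4), followed by division by $P'$, therefore gives
$$[\nabla\psi]_{C^\mu(B_{z_n/8}(z))}\le CKz_n^{-\sigma}.$$
Pairs of points with $|y-z|\ge z_n/8$ are covered by the $C^{1,\alpha}$ bound. This proves (4.5).

*Step 3: proof of (4.6).* Mollifying (4.8) in $z'$, we may assume that $\phi\in C_c^\infty(B'_{3/2})$. The symbol of $-L_0$ at $(\eta,\tau)\in\mathbb R^{n-1}\times\mathbb R$ is the $\sigma$-th power of a positive definite quadratic form. It thus factors as
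$$c\,(m(\eta)+i\tau)^\sigma\,(\overline{m(\eta)}-i\tau)^\sigma,$$
where $m$ is smooth away from $0$, positively $1$-homogeneous, and $\operatorname{Re}m\ge c|\eta|$. Define
$$e_\eta(t):=\frac{m(\eta)^\sigma}{\Gamma(\sigma)}\int_{t_+}^\infty\lambda^{\sigma-1}e^{-m(\eta)\lambda}\,d\lambda,\qquad\omega_0(z):=\int e^{i\eta\cdot z'}e_\eta(z_n)\,\hat\phi(\eta)\,\frac{d\eta}{(2\pi)^{n-1}} .$$
The functions $e_\eta$ are uniformly bounded and equal $1$ for $t\le0$.

The Fourier transform of $e_\eta'$ is $-m^\sigma(m+i\tau)^{-\sigma}$. Its product with the symbol is a multiple of $(\bar m-i\tau)^\sigma$, the transform of a distribution supported in $\{t\le0\}$. So $L_0(e^{i\eta\cdot z'}e_\eta(z_n))$ is independent of $z_n>0$. Letting $z_n\to\infty$, we see that it vanishes.

Hence $L_0\omega_0=0$ in $\{z_n>0\}$, and $\omega_0=\phi$ in $\{z_n\le0\}$. Also $\omega_0$ is continuous and tends to $0$ at infinity in $\{z_n\ge0\}$. The maximum principle gives $\|\omega_0\|_\infty\le\|\phi\|_\infty$.

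We now apply (4.7) to $\omega-\omega_0$. On $\{z_n=0\}$,
$$\frac{\omega-\omega_0}{z_n^\sigma}=\frac{m(D')^\sigma\phi}{\Gamma(1+\sigma)}-\frac{1+\sigma}b\,\psi(\cdot,0).$$
So $\|m(D')^\sigma\phi\|_{C^{1,\alpha}(B'_{5/2})}$ is bounded by the right side of (4.6). The same holds outside $B'_2$, since the kernel of $m(D')^\sigma$ is smooth and homogeneous away from the origin. Finally, $m^\sigma$ is an elliptic multiplier of order $\sigma$, so
$$\|\phi\|_{C^{1,\alpha+\sigma}}\le C\big(\|m(D')^\sigma\phi\|_{C^{1,\alpha}(\mathbb R^{n-1})}+\|\phi\|_\infty\big).$$
This proves (4.6). ∎

### 4.3. Completion of the proof

*Proof of Theorem 1.1.* Given $\beta$, choose $\alpha$ so that $\theta:=\beta-1-\mu>0$ is not an integer. Then $\beta-\sigma=1+\alpha+\theta$.

Extend the function $U$ of Corollary 3.4 by the reflection in the definition of $\mathcal X_\alpha$, and let $\ell(z):=\nabla U(0)\cdot z$. Put
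$$U_r:=r^{-1}U(r\,\cdot),\qquad h_r:=U_r(\cdot,0),\qquad\varphi_r:=r^{-1-\sigma}\varphi(r\,\cdot).$$
Then $w_r(z',U_r(z))=\varphi_r(z')+P(z)$ in $Q$. As $r\to0$, we have $\varphi_r\to0$ in $C^{1,\mu}$ and, by (3.5), $U_r\to\ell$ in $\mathcal X_\alpha$.

Let $\rho<1$, let $\chi\in C_c^\infty(B'_\rho)$ equal $1$ near $0$, and let $\Theta_\lambda(z'):=z'+\lambda\chi(z')$. Let $\mathcal B$ be the space of triples $(\lambda,\phi,\psi)\in\mathbb C^{n-1}\times C^{1,\mu}\times\mathcal X_\alpha$ such that $\phi$ and $\psi$ vanish for $|z'|\ge\rho$. With $Y:=(\Theta_\lambda,\,U_r+\psi,\,\varphi_r+\phi+P)$, define
$$\mathcal F_1:=\mathcal N(r^\sigma,Y)-G(Y)\ \in C^{\mu-s}(\overline{Q_3^+}),$$
$$\mathcal F_2:=\varphi_r+\phi+P-w_r(\Theta_\lambda,U_r+\psi)\ \in C^{1,\mu}(\overline Q\cap\{z_n\ge1\}).$$
For small $r$, both maps are holomorphic near $0\in\mathcal B$, by Lemma 4.1(ii) and Proposition 4.2.

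Write $D\mathcal F_i$ for the differential at $0$ in the direction $(0,\phi,\psi)$, and put
$$S:=\|\phi\|_{C^{1,\mu}}+\|\psi\|_{\mathcal X_\alpha},\qquad S_0:=\|\phi\|_{C^1}+\|\psi\|_{C^1}.$$
Because of the supports, $S_0\le C\rho^\alpha S$. By Lemma 4.1(ii),
$$\|D\mathcal F_1-\mathcal A(\phi,\psi)\|\le o_r(1)S+C_rS_0 .$$
Next, $D\mathcal F_2=\phi-\partial_tw_r(z',U_r)\,\psi$. For $z_n\ge1$ the coefficient is of class $C^{1,\mu}$, and it equals $P'/\partial_nU_r\ge c$, uniformly in $r$. Hence
$$\|\psi\|_{C^{1,\mu}(Q\cap\{z_n\ge1\})}\le C\big(\|D\mathcal F_2\|+\|\phi\|_{C^{1,\mu}}\big)+C_rS_0 .$$
Combining these bounds with Lemma 4.3, we obtain
$$S\le C\Big(\|D\mathcal F_1\|+\|D\mathcal F_2\|+\min\big\{\|\phi\|_{C^{1,\mu}},\|\psi(\cdot,0)\|_{C^{1,\alpha}}\big\}\Big)+\big(o_r(1)+C_r\rho^\alpha\big)S .$$
We fix $r$, and then $\rho$, so small that the last term is absorbed. Then both maps
$$\mathcal F:=(\lambda,\mathcal F_1,\mathcal F_2,\phi)\qquad\text{and}\qquad\tilde{\mathcal F}:=(\lambda,\mathcal F_1,\mathcal F_2,\psi(\cdot,0))$$
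have differentials at $0$ that are bounded below. Their last components are measured in $C^{1,\mu}$ and $C^{1,\alpha}$ respectively.

For small real $\lambda$, let
$$\phi_\lambda:=\varphi_r\circ\Theta_\lambda-\varphi_r,\qquad\psi_\lambda(z):=U_r(\Theta_\lambda(z'),z_n)-U_r(z).$$
These functions are bounded in $C^2$ and $\mathcal X_\gamma$ respectively, and tend to $0$ in $C^1$. By interpolation, $(\lambda,\phi_\lambda,\psi_\lambda)\to0$ in $\mathcal B$ as $\lambda\to0$.

The corresponding maps $Y$ all parametrize the same piece of the graph of $w_r$. So $\mathcal F_1=\mathcal F_2=0$ along this curve, by (4.1), and there
$$\mathcal F=(\lambda,0,0,\varphi_r\circ\Theta_\lambda-\varphi_r),\qquad\tilde{\mathcal F}=(\lambda,0,0,h_r\circ\Theta_\lambda-h_r).$$
By Lemma A.1, if either of these two curves is $C^\theta$, or analytic, then so is $(\lambda,\phi_\lambda,\psi_\lambda)$, and hence so is the other.

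By Lemma A.2, this says that $\varphi\in C_*^{1+\mu+\theta}$ near $0$ if and only if $h\in C_*^{1+\alpha+\theta}$ near $0$, and likewise for analyticity.

For the $C^\infty$ statement, we repeat the argument at each nearby point of the trace. To keep the same coordinates, one subtracts from $w$ and $\varphi$ the affine Taylor polynomial of $\varphi$ at that point. In the denominator of $\mathcal N$ this replaces $\kappa W$ by $\kappa W$ plus a fixed real linear function of $\Theta$. The only effect is that $|Mz|^2$ is replaced by another positive definite quadratic form, for which Lemmas 4.1 and 4.3 hold with the same proofs. ∎

## 5. Cusps of the trace and proofs of Corollary 1.2 and Theorem 1.3(ii)

### 5.1. Stickiness in thin shells

Let $\varphi$ have bounded $C^2(\mathbb R^{n-1})$ norm, with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. Let $K$ be a bounded domain, as regular as $\varphi$, which coincides with $\{\xi>\varphi(x')\}$ in $\{|x'|,|\xi|<2r_1\}$, for a small $r_1$. Choose a smooth open set $K_\delta\Subset K$ such that
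$$\Omega:=K\setminus\overline{K_\delta}$$
lies within distance $\delta$ of $\partial K$. Take $u_0\in C_c^\infty(K)$ equal to $1$ on $K_\delta$, and let $E$ be the minimizer. By comparison with half-spaces, $0\le u\le1$. In this section, constants are independent of $\delta$.

Let $E_1:=\{t<\chi_K\}$ and $V:=E_1\setminus E\subset\Omega\times[0,1]$. For $|x'|<r_1$ and $0<t<1$, set
$$\bar v(x):=\max\Big(\{0\}\cup\big\{\xi-\varphi(x'):\ |\xi|\le r_1,\ (x,\xi)\in\overline V\big\}\Big).$$
This function is upper semicontinuous, and $\bar v\le C\delta$. If $\bar v(x',t)=0$, then $h(x')\ge t$.

The function
$$g_0(X):=\int\frac{\tilde\chi_{E_1}(Y)-\tilde\chi_{\{\xi>\varphi\}}(Y)}{|X-Y|^{n+1+s}}\,dY$$
is smooth in $\{|x'|,|\xi|<2r_1,\ 0<t<1\}$ and does not depend on $\delta$. On the wall we have $H_{E_1}=2\mathcal H_\infty\varphi+g_0$. For a ball $B\Subset B'_{r_1}\times(0,1)$, let
$$I_B(X):=2\int_{V\setminus(B\times(-r_1,r_1))}\frac{dY}{|X-Y|^{n+1+s}} .$$

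Let $b\ge0$ have bounded $C^2(\mathbb R^n)$ norm. Suppose that $\bar v\le b$ in $B$ and that $\bar v(x^*)=b(x^*)>0$ at some $x^*\in B$. Then, with $X^*:=(x^*,(\varphi+b)(x^*))$,
$$0\le2\mathcal H_\infty(\varphi+b)(x^*)+g_0(X^*)+I_B(X^*). \tag{5.1}$$
Indeed, near $X^*$ we have $E^c\subset\mathcal C$, so there $E$ minimizes among its supersets. It also has an interior tangent ball at $X^*$. Under these two conditions, [CRS, Theorem 5.1] gives $H_E(X^*)\ge0$. To conclude, use $\tilde\chi_E=\tilde\chi_{E_1}+2\chi_V$ and the inclusion $V\cap(B\times(-r_1,r_1))\subset\{\varphi<\xi\le\varphi+b\}$.

**Lemma 5.1.** *There are $0<t_1<t_2<1$ such that $t_1\le h(0)\le t_2$ for all small $\delta$. In particular, the origin is a point of stickiness.*

*Proof.* The set $E_1$ is obtained from $K\times\mathbb R$ by adding $K^c\times(-\infty,0)$ and removing $K\times[1,\infty)$. So $H_{E_1}(0,t,0)$ tends to $-\infty$ as $t\downarrow0$ and to $+\infty$ as $t\uparrow1$.

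Choose a ball $B$, centered at some $(0,t_1)$, over which $H_{E_1}<-1$ on the wall. Let $\zeta\ge0$ be smooth, equal to $0$ in $\frac12B$ and to $1$ outside $\frac34B$. If $\bar v\not\equiv0$ in $\frac12B$, then $b=C\delta\zeta+\tau$ touches $\bar v$ from above in $\frac34B$, for some $\tau\in(0,C\delta]$. Then (5.1) gives $0\le-1+O(\delta)$, which is false. Hence $h(0)\ge t_1$.

Now (2.1) applies. For $t$ slightly smaller than $h(0)$, it gives $H_{E_1}(0,t,0)\le H_E(0,t,0)\le0$. Thus $h(0)\le t_2$. ∎

*Proof of Corollary 1.2.* The regularity is Theorem 1.1 with $\beta=3$. For optimality, apply Lemma 5.1 with $\varphi=|x_1|^3$ near $0$. This function is not $C_*^{3+\epsilon}$ for any $\epsilon>0$. By Theorem 1.1, $h$ is not $C_*^{3-\sigma+\epsilon}$. ∎

### 5.2. Formation of a cusp

*Proof of Theorem 1.3(ii).* Let $\theta:=\beta-1-s\in(0,1)$ and
$$Lf(x):=\mathrm{p.v.}\int_{\mathbb R^n}\frac{f(x+y)-f(x)}{|y|^{n+1+s}}\,dy .$$
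Take an even, periodic $C^\theta$ function $f(x_1)$ with zero mean, equal to $-|x_1|^\theta$ near $0$. Let $\varphi(x_1)$ be the even periodic solution of $L\varphi=f$ with $\varphi(0)=0$. By Schauder estimates, $\varphi\in C^\beta$. We use this $\varphi$ in the construction above, and set $x_0:=(0,h(0))$ and $X_0:=(x_0,0)$.

Let $b_0\in C_c^\infty(-1,1)$ be a nonnegative bump with its maximum at $0$. Then $Lb_0<0$ near $0$. After multiplication by a small constant,
$$0\le b_0\le1,\qquad Lb_0\le|x_1|^\theta-c_0\ \text{ in }\mathbb R,\quad\text{with }c_0>0.$$
Fix $m\in(2+s,\beta/\theta)$, which is possible because $\theta<1$. Put $\ell:=(C_2r)^{1/\theta}$, with $C_2$ large. Then choose $r_0$ so small that $\ell\le r/2$ and $\ell^\beta\le r^m$ for $r\le r_0$. We claim that, if $\delta$ is small,
$$\bar v\le\ell^\beta b_0(x_1/\ell)\quad\text{in }B_r(x_0),\qquad\text{for all }r\le r_0. \tag{5.2}$$

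For small $\delta$ we have $\bar v\le r_0^m$. Also, (5.2) implies $\bar v\le r^m$ in $B_r(x_0)$. By induction over dyadic ranges of $r$, it therefore suffices to prove (5.2) assuming that $\bar v\le\rho^m$ in $B_\rho(x_0)$, wherever $\bar v$ is defined, for all $\rho\ge2r$.

Let $B:=B_{4r}(x_0)$. Since $m>2+s$, for $|X-X_0|\le3r$ we have
$$|\nabla I_B(X)|\le C+C\sum_{j\ge0,\ 2^jr\le1}(2^jr)^{m-2-s}\le C .$$
Let $\zeta\ge0$ be smooth, equal to $0$ in $B_1$ and to $1$ outside $B_2$. If (5.2) fails, then for some $\tau>0$ the function
$$b:=\ell^\beta b_0(x_1/\ell)+(4r)^m\zeta\big((x-x_0)/r\big)+\tau$$
touches $\bar v$ from above in $B$, at a point $x^*\in B_{2r}(x_0)$. By (2.1),
$$0=H_E(X_0)\ge2\mathcal H_\infty\varphi(x_0)+g_0(X_0)+I_B(X_0).$$
By Lemma 5.1, $\nabla g_0$ is bounded near $X_0$, uniformly in $\delta$. Subtracting from (5.1), we get
$$\mathcal H_\infty(\varphi+b)(x^*)-\mathcal H_\infty\varphi(x_0)\ge-Cr. \tag{5.3}$$

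In (5.3) we may replace $\mathcal H_\infty$ by $L$, at a cost $O(r)$. Indeed, the functions $(\varphi+b)(x^*+y)$ and $\varphi(x_0+y)$ have bounded Hessians. Their gradients are $O(\min\{r+|y|,1\})$ and differ by $O(r)$. The function $F(\lambda)-\lambda$ is odd, with derivative $O(\lambda^2)$. So the error is at most
$$Cr^{3-s}+Cr\int_{\mathbb R^n}\min\{|y|^2,1\}\,|y|^{-n-s}dy\le Cr .$$
Therefore, with $C$ independent of $C_2$,
$$-Cr\le-|x_1^*|^\theta+Lb(x^*)\le-c_0\ell^\theta+Cr^{m-1-s}\le(C-c_0C_2)\,r .$$
This is false for large $C_2$, and (5.2) is proved.

By (5.2), $\bar v(\pm\ell e_1,h(0)+r/2)=0$. Hence $h(\pm\ell e_1)\ge h(0)+\ell^\theta/(2C_2)$ for all small $\ell$. ∎

## Appendix A. From regularity in a parameter to regularity in space

**Lemma A.1.** *Let $\mathcal F$ be a holomorphic map between complex Banach spaces, defined near $0$, with $\|D\mathcal F(0)x\|\ge c\|x\|$ for all $x$. Let $x(\lambda)$ be defined for small $\lambda\in\mathbb R^m$ and continuous at $0$, with $x(0)=0$. If $y:=\mathcal F\circ x$ is $C^\theta$ near $0$, with $\theta>0$ not an integer, or is real analytic near $0$, then so is $x$.*

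*Proof.* Near $0$, the differential $D\mathcal F$ is uniformly bounded below and $\|x-\bar x\|\le C\|\mathcal F(x)-\mathcal F(\bar x)\|$. This settles the case $\theta<1$.

If $\theta>1$, then $x$ is Lipschitz and
$$D\mathcal F(x(\lambda))\,\frac{x(\lambda+\tau e_i)-x(\lambda)}\tau\longrightarrow\partial_iy(\lambda)\quad\text{as }\tau\to0 .$$
So the difference quotients are Cauchy, and $\partial_ix$ exists. It satisfies $D\mathcal F(x)\partial_ix=\partial_iy$, hence is continuous. The map $(x,\dot x)\mapsto(\mathcal F(x),D\mathcal F(x)\dot x)$ is holomorphic. Its differential at $(0,\partial_ix(0))$ is triangular and bounded below. Applying the statement for $\theta-1$ to $(x,\partial_ix)$, we conclude by induction.

If $y$ is analytic, the same argument at every nearby point shows that $x$ is smooth. Let $x_j$ be the Taylor coefficients of $\tau\mapsto x(\lambda_0+\tau e)$, with $\lambda_0$ small and $|e|=1$. By the chain rule and Cauchy's estimates,
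$$c\|x_j\|\le K^j+\sum_{k\ge2}K^k\sum_{\substack{j_1+\dots+j_k=j\\ j_i\ge1}}\|x_{j_1}\|\cdots\|x_{j_k}\|\qquad(j\ge1),$$
uniformly in $\lambda_0$ and $e$. So the $\|x_j\|$ are majorized by the coefficients of the analytic solution of
$$c\,\zeta=\frac{K\tau}{1-K\tau}+\frac{K^2\zeta^2}{1-K\zeta},\qquad\zeta(0)=0 .$$
Thus $\|x_j\|\le C^j$, and $x$ is analytic. ∎

**Lemma A.2.** *Let $\chi\in C_c^\infty(\mathbb R^m)$ equal $1$ near $0$, and let $\Theta_\lambda:=\mathrm{id}+\lambda\chi$. Let $\nu\in(0,1)$, and let $\theta>0$ not be an integer. If $f$ is $C_*^{1+\nu+\theta}$ (respectively, analytic) near $\operatorname{supp}\chi$, then the curve $\lambda\mapsto f\circ\Theta_\lambda-f\in C^{1,\nu}$ is $C^\theta$ (respectively, analytic) near $0$. Conversely, this property of the curve implies that $f$ is $C_*^{1+\nu+\theta}$ (respectively, analytic) near $0$.*

*Proof.* After a cutoff, take a Littlewood–Paley decomposition $f=\sum_{j\ge0}f_j$, with $\|D^kf_j\|_\infty\le C_k2^{j(k-1-\nu-\theta)}$. Then $\|D_\lambda^k(f_j\circ\Theta_\lambda)\|_{C^{1,\nu}}\le C_k2^{j(k-\theta)}$, and summing shows that the curve is $C^\theta$. If $f$ is analytic, the curve extends holomorphically to small complex $\lambda$.

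Conversely, $f\circ\Theta_\lambda=f(\cdot+\lambda)$ near $0$. Evaluation at $0$ settles the analytic case. In the other case, let $k:=\lfloor\theta\rfloor+1$. The finite differences of $f$ satisfy, near $0$,
$$|\Delta_\lambda^{k+2}f|\le C|\lambda|^{1+\nu}\,\|\Delta_\lambda^kf\|_{C^{1,\nu}}\le C|\lambda|^{1+\nu+\theta}.$$
This characterizes $C_*^{1+\nu+\theta}$. ∎
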